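\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\V{\mathcal{V}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\tb{\tilde\beta}
\def\vt{\vartheta}
\def\vol{\mathsf{v}}
\def\dv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Sharpness of Leray's Bound on Singular Times for the\\
Unforced Navier--Stokes Equations in Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\alpha<1/2$ we construct a bounded domain in $\R^3$ and smooth, compactly
supported initial data for which the unforced Navier--Stokes equations with the no-slip
condition have a Leray solution whose singular times form a set of Hausdorff dimension
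greater than $\alpha$. Thus Leray's upper bound $1/2$, which holds in all bounded domains,
cannot be lowered. The boundary is smooth outside a Cantor set of dimension between
$2\alpha$ and $1$, and the velocity becomes unbounded at every point of that set.

\medskip
\noindent{\it MSC (2020)}: 35Q30, 35B44, 76D05.
\end{abstract}

\section{Introduction}

This paper concerns the singularities of solutions to the initial-boundary value problem
\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla u+\nabla\pi&=\nu\Delta u,\qquad \dv u=0&&\text{in }\Omega\times(0,\infty),\\
u&=0&&\text{on }\partial\Omega\times(0,\infty),\\
u(\cdot,0)&=u_0&&\text{in }\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^3$ is a bounded domain and $\nu>0$. Let $\V=\V(\Omega)$ be the closure
in $H^1_0$ of the space $C^\infty_{0,\sigma}(\Omega)$ of solenoidal test fields. A \emph{Leray
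solution} is a weak solution in $L^\infty_tL^2_x\cap L^2_t\V$ that is weakly continuous in
$L^2$ and satisfies the energy inequality starting from $t=0$ and from almost every later
time. A time $t$ is \emph{singular} if $\|\nabla u\|_{L^2(\Omega)}$ is essentially unbounded
near $t$. A point $(x,t)$ is \emph{singular} if $u$ is essentially unbounded near it. Our
results are as follows.

\begin{thm}\label{main-1}
Let $\nu>0$ and $0<\alpha<1/2$. There are a bounded domain $\Omega\subset\R^3$, a compact set
$\mathcal C\subset\partial\Omega$ outside which $\partial\Omega$ is $C^\infty$, and a nonempty
open set $\mathcal U\subset\V$ with the following property. For each
$u_0\in\mathcal U\cap C^\infty_{0,\sigma}(\Omega)$, problem \eqref{NS} has a Leray solution $u$
such that
\begin{equation}
\dim_{\mathcal H}\{t>0:\ t\text{ is a singular time of }u\}>\alpha .
\end{equation}
Moreover, $2\alpha<\dim_{\mathcal H}\mathcal C<1$, and for each $x\in\mathcal C$ there is a
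time $t$ for which $(x,t)$ is a singular point.
\end{thm}

\begin{thm}\label{main-2}
Let $r>2$ and $q>4$. The domain in Theorem \ref{main-1} can be chosen so that, for some
$T<\infty$, these solutions also satisfy
\begin{equation}\label{div}
\int_0^T\|\nabla u\|_{L^2(\Omega)}^r\,dt=\int_0^T\|u\|^q_{L^q(\Omega)}\,dt
=\int_0^T\|u\|^8_{L^4(\Omega)}\,dt=\infty .
\end{equation}
\end{thm}

Fujita and Kato \cite{FK} obtained local strong solutions of \eqref{NS} from the Stokes
semigroup. To carry their method to rough boundaries, resolvent estimates for the Stokes
operator have been proved in Lipschitz domains by Shen \cite{Shen12,Shen26} and in $C^1$
domains by Geng and Shen \cite{GS1,GS2}. In the $L^2$ setting the method needs no boundary
regularity at all: a local solution in the Serrin class $L^8_tL^4_x$ exists in any domain, and
every Leray solution agrees with it \cite{Mon}, \cite[Chapter V]{Sohr}. The question behind
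this theory is whether the local solution lasts forever. The last equality in \eqref{div}
shows that it need not.

\begin{cor}
For the domain and the data of Theorem \ref{main-2}, the strong solution of \eqref{NS} has a
finite lifespan.
\end{cor}

What can happen afterwards is restricted by the work of Leray \cite{Leray}. The singular times
of a Leray solution have $1/2$-dimensional Hausdorff measure zero \cite{Sch76}, and the
argument does not use smoothness of the boundary (see \cite{Hey}). Interior singular points of
suitable solutions have one-dimensional parabolic measure zero \cite{CKN}. Scheffer \cite{Sch87}
showed that the latter exponent is sharp for the Navier--Stokes \emph{inequality}, using a
branching self-similar construction. For the equations themselves, blowup in $\R^3$ under a
smooth external force was recently obtained in \cite{OAI} (see also \cite{LR}), and countably
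many blowup times under nonsmooth forces in \cite{GG}. Tao \cite{Tao} proved blowup without a
force for an averaged equation.

Theorems \ref{main-1} and \ref{main-2} are about the true equations with no force. They show
that neither Leray's exponent $1/2$ nor the time exponent $2$ of the energy class can be
improved by an argument valid in all domains. Their scope should also be clear. The domain has
infinitely many holes and is not Lipschitz near $\mathcal C$. The singular points we produce
lie on the boundary, and we do not reach the endpoint $\alpha=1/2$. Nothing is claimed about
$\R^3$ or about smooth, $C^1$ or Lipschitz domains.

The domain is a hydraulic circuit indexed by a tree. Its active element is a \emph{switch}: a
long pipe filled with tiny obstacles, which exert an anisotropic friction concentrated in thin
layers. The flow along the layers meets little resistance. A cross flow, however, grows
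exponentially from a tiny seed, and after a delay set by the seed it suddenly drives the fluid
through the layers. The current stops, and a short, strong pressure pulse is released. This
pulse charges smaller copies of the circuit. One pulse has enough energy for many copies, and
different seeds make them fire at different times. This produces a Cantor set of singular
times.

We do not try to exclude turbulence where the pipes meet. Instead we compare $u$ with an
explicit field driven by the \emph{actual} fluxes of $u$, and we estimate the difference in
the energy norm, one vertex of the tree at a time. The main analytic point is that this
estimate can be localized although the pressure is nonlocal. For this we show that the relevant
functionals of $u$ have slightly more than half a derivative in time.

Several ideas come from earlier work. A fluid machine that rebuilds itself at a smaller scale,
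with a delay created by exponential growth from a seed, was proposed by Tao \cite{Tao}.
Branching to obtain a Cantor set is Scheffer's idea \cite{Sch87}. Friction due to small
obstacles is Brinkman's law. Our correctors are of the type used by Allaire \cite{All}, and
relative energy at small viscosity was used in this context by H\"ofer \cite{Hof}. Compressing a
pulse by interrupting an inductive current is standard in electrical engineering.

Section \ref{s-switch} treats a one-dimensional model of the switch. The domain is built in
Section \ref{s-domain} and the comparison field in Section \ref{s-approx}. Sections
\ref{s-time} and \ref{s-energy} contain the time regularity and the energy estimates. The
theorems are proved in Section \ref{s-proof}, and an approximation lemma is proved in the
Appendix.

We use the following facts about Bogovski\u{\i}'s operator $B$ on a bounded Lipschitz domain
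\cite[Section III.3]{Galdi}, \cite{GHH}. If $g$ has mean zero, then $\dv Bg=g$. The operator is
bounded from $L^2$ to $H^1_0$ and from $(H^1)^*$ to $L^2$, hence from $(H^{2/5})^*$ to
$H^{3/5}_0$. In particular $\|B\dv f\|_2\le C\|f\|_2$ if $f\cdot n=0$ on the boundary. We apply
$B$ to a general $g$ after subtracting its mean. Fields on $\Omega$ are extended by zero. It
suffices to prove the theorems for one value of $\nu$, since the others follow by rescaling $u$
and $t$.

\section{The switch}\label{s-switch}

Fix a large integer $m$ and set
$$K=50e^{180},\quad\theta=200,\quad T_*=63+21K\theta,\quad S=60+T_*,\quad M=1000K\theta .$$
Choose $\beta>0$ with $e^{-\beta(S+1)}\ge0.995$. Then choose $\rho>0$ small, and put
$\rho_1=\rho/100$. Finally choose $\lambda>0$ small with $1/\lambda\in\mathbb N$, and put
$n=\lambda^{-m}$ and $W=(n/\lambda)^4$. Throughout the paper, $C$ and $c'$ denote positive
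constants that may depend on $m,\beta,\rho$ but not on $\lambda$.

There are two types of switch, labelled by $L\in\{1,2\}$:
$$L=2:\ \ \kappa=\lambda^{-2},\ g_*=1;\qquad\qquad L=1:\ \ \kappa=(n/\lambda)^2,\ g_*=1.2 .$$
A switch has a \emph{seed} $\sigma=e^{-\theta'\kappa/\rho}$, with $\theta'\in[\theta,2\theta]$,
and a parameter $\mu\in[1/2,3]$. Let $d=e^{-\kappa^2}$, $c=\kappa/(\rho W)$ and
$\tb=\beta/\kappa$. Let $a\ge0$ be a smooth function on $\R/\mathbb Z$ with mean $\av a=1$,
supported in the \emph{screen} $[0,d]$. Given a continuous function $i(s)$, consider
\begin{equation}\label{sw}
\left\{\begin{aligned}
e_s+Ve_y+\tb e&=a(y)(P-e),& P&=i+D-c^2\rho V,\\
V_s&=-\mu V+F/\rho+\sigma i,\qquad& D&=\av e,\quad F=\av{a(P-e)},
\end{aligned}\right.
\end{equation}
for $e(y,s)$ and $V(s)$. The initial data are zero unless stated otherwise. Put
$$\D=D-\sigma c^2\rho^2\int_0^se^{-\tb(s-s')}V\,ds',\qquad P^*(s)=\sup_{[0,s]}|P| .$$
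The characteristics of the first equation will be called \emph{parcels}. Integration along them
shows that $e$ lies between $\min(0,\inf P)$ and $\max(0,\sup P)$, taken over the past, and that
\begin{equation}\label{b1}
D_s+\tb D=F,\qquad|F|\le2P^*,\qquad|e_y|\le2P^*\|a'\|_\infty/\tb .
\end{equation}
The equation for $V-D/\rho$ gives $|V|\le|V(0)|+C\sup|D|+2\sigma\sup|i|$. So the solution is
global, and for bounded $i$ it grows at most like $e^{3s}$. Integrating over $[d,1]$, and
writing $X=V-\rho^{-1}\int_0^de\,dy$, we obtain
\begin{gather}
\av{|e|}\le dP^*+P^*\int_0^se^{-\tb(s-s')}|V|\,ds',\label{b2}\\
X_s=\big(\rho^{-1}[e(d,s)-e(0,s)]-\mu\big)X+\sigma i+O\big(dP^*(1+P^*)\big).\label{X}
\end{gather}

\begin{lemma}\label{sleep}
Suppose $i^*=\sup_{[0,s]}|i|\le\rho/16$. Then on $[0,s]$ we have $|P|\le2i^*$,
$|V|\le C\sigma i^*$ and $|D|+|\D|\le C\sigma\kappa\,i^*$.
\end{lemma}

\begin{proof}
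While $P^*\le2i^*$, the coefficient of $X$ in \eqref{X} lies in $[-4,-1/4]$. This bounds $V$,
and \eqref{b2} then bounds $D$ and $\D$. These bounds give $P^*\le1.5\,i^*$, so they persist.
\end{proof}

Call $g$ \emph{admissible with waking time $s_0$} if the following hold on $[0,s_0+T_*\kappa]$:
\begin{itemize}
\item $-\lambda^{1/8}\le g\le4M$ and $|g_s|\le5M/\kappa$;
\item $g<\rho_1$ before $s_0$, $g(s_0)=\rho_1$, and $g\ge\rho_1/2$ after $s_0$;
\item $g$ first equals $g_*$ at a time $s'\le s_0+61\kappa$, and $g\ge0.99g_*$ after $s'$.
\end{itemize}
We also admit the \emph{initial case} $g=2e^{-\tb s}$, $V(0)=\sigma$, with $s_0=s'=0$.

\begin{lemma}\label{fire}
Let $g$ be admissible, and suppose that
\begin{equation}\label{loop}
i=\frac{g-D}{1+L}+\xi,\qquad|\xi|\le\lambda^{1/3}.
\end{equation}
Then $V$ first reaches $K$ at a \emph{firing time} $s_f\in[s_0+1,s_0+(T_*-1)\kappa]$, and
$|P|\le M+2$ on $[0,s_f+S]$. The output
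$$g^+(s)=\frac{2L}{1+L}\int_0^se^{-\beta(s-s'')}F(s'')\,ds''$$
is admissible for a switch of the other type, with parameter $\kappa^+$, in the time variable
$\kappa^+s$. Its waking time corresponds to some $s\in[s_f-1,s_f+60]$. Apart from the initial
case, Lemma \ref{sleep} applies up to $s_1=s_0+\rho_1\kappa/(5M)$, and $i\ge\rho_1/10$ on
$[s_0,s_1]$.
\end{lemma}

\begin{proof}
We argue as long as $|P|\le2M$. This bound will be improved in Step 3. We have
$P=(g+LD)/(1+L)+O(\lambda^{1/3})$. Since $D\ge\min e$, a continuity argument gives
$e\ge-C\lambda^{1/8}$ at all times and $P\ge0.3g$ after $s_0$. Let $s_*$ be the first time with
$|V|=\kappa^{-2}$. By \eqref{b2}, $\av{|e|}\le C/\kappa$ up to $s_*$.

\emph{Step 1. The seed.} Up to $s_1$ we have $|g|\le2\rho_1$, so Lemma \ref{sleep} applies.
There $i\ge-C\lambda^{1/8}$, and $i\ge\rho_1/10$ after $s_0$. By \eqref{X},
$V\ge-C\sigma\lambda^{1/8}$ on $[0,s_1]$ and $V\ge c'\sigma$ on $[s_0+\log\kappa,s_1]$.

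Suppose that $V>0$ on $[s_1,s]$ and $\int_{s_1}^sV\le1/2$. At time $s_0+\log\kappa$, the parcel
that reaches $y=0$ at time $s$ lay in $[-0.6,-c'\sigma\kappa]$. The bounds on $V$ show that it
had then been outside the screen for a time at least $c'\kappa\lambda^{-1/8}$, if it had ever
been inside. The damping $\tb$ therefore gives
\begin{equation}\label{fresh}
|e(0,s)|\le\lambda/n .
\end{equation}
So the coefficient in \eqref{X} is at least $-4$, and $V\ge c'\sigma$ persists as long as
$\int_{s_1}^sV\le1/2$ and $i\ge\rho_1/10$. A parcel then crosses the screen in a time at most
$Cd/\sigma$. In the initial case take $s_1=0$; the same conclusions hold, with $e(0,s)=0$.

\emph{Step 2. Growth.} Up to $s'+1$ we have $|P|\le1$, so \eqref{X} gives
$X\le C\sigma e^{124\kappa/\rho}\le e^{-\kappa}$. Hence $s_*>s'+1$. From then on, while
$V\le K$, a parcel leaving the screen has accumulated $\int a\,ds\ge1/K$. Thus
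$e(d,s)\ge g/(4K)$ and, since $\rho$ is small,
\begin{equation}\label{grow}
X_s\ge\frac{g}{10K\rho}\,X .
\end{equation}
Consequently $\int_{s_1}^sV\le11K\rho V(s)+C/\kappa$, and \eqref{b2} gives
$|D|\le22MK\rho V+C/\kappa$. For small $\rho$ the two conditions at the end of Step 1 are
therefore maintained until $V=K$. By \eqref{grow},
$$s_f\le s'+21K\theta\kappa,\qquad s_f-s_*\le21K\rho\log\kappa,\qquad
|D|\le\rho_1/4\ \text{ on }[0,s_f-1].$$
Also $g<M$ up to $s_f$. Otherwise $g\ge M/2$ on an interval of length $\kappa/10$ in
$[s'+1,s_f]$, and \eqref{grow} would multiply $X\ge c'\sigma$ by $e^{5\theta\kappa/\rho}$.

\emph{Step 3. Discharge.} On $[s_*,s_f+S]$ we have $g=\bar g+O(\lambda)$, where
$\bar g=g(s_f)\in[0.99g_*,M]$. Let $N(s)=\int_{s_*}^sF_-$. Then
$P(s'')\le P(s)+N(s)+C\lambda^{1/3}$ for $s_*\le s''\le s$. Write $e=e^0+e^1$, where $e^0$ solves
the first equation of \eqref{sw} with $P=0$ and $e^0(s_*)=e(s_*)$. Then
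$e^1\le P+N+C\lambda^{1/3}$, while $\av{|e^0|}$ and $\int\av{a|e^0|}\,ds$ are at most
$C/\kappa$. Hence
$$N_s\le N+C\lambda^{1/3}+\av{a|e^0|}.$$
If $21K\rho(2m+2)\le1/12$, Gronwall's inequality gives
\begin{equation}\label{mono}
N+\av{(P-e)_-}\le C\lambda^{1/4}.
\end{equation}
Since $\av{P-e}=(\bar g-D)/(1+L)+O(\lambda^{1/3})$, we get $D\le\bar g+C\lambda^{1/4}$, and
hence $|P|\le M+2$.

By \eqref{sw} and \eqref{mono}, $V(s)\ge e^{-3(s-s'')}V(s'')-C\lambda^{1/4}$ for
$s_f\le s''\le s\le s_f+60$. In particular $V\ge49$ there. Suppose a parcel crosses the screen
with maximal speed $V_1$. It accumulates $\int a\,ds\ge1/V_1$, and it completes its next
crossing within a time $1.6/V_1$ of attaining that speed. Thus every parcel accumulates
$\int a\,ds\ge1/4$ in each unit time interval. Integrating \eqref{sw} along parcels, and using
\eqref{mono} and $1-e^{-1/4}>1/5$, we find
$$D(s+1)-D(s)\ge\tfrac15\av{P-e}(s)-C\lambda^{1/4}\ge\tfrac1{15}(\bar g-D(s))-C\lambda^{1/4}.$$
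Sixty steps give $D(s_f+60)\ge0.98\,\bar g$.

\emph{Step 4. The output.} By \eqref{b1}, $|g^+|\le3\sup|D|$ and $|g^+_s|\le5M$. So
$|g^+|\le4M$ always, $|g^+|\le C/\kappa$ before $s_*$, and $g^+<\rho_1$ before $s_f-1$. By
\eqref{mono}, $g^+(s)\ge e^{-\beta(s-s'')}g^+(s'')-C\lambda^{1/4}$ for $s_*\le s''\le s$.
Finally,
$$g^+(s_f+60)\ge\tfrac{2L}{1+L}\cdot0.995\,(0.97g_*-0.01).$$
This exceeds $1.2$ if $L=2$, and exceeds $1$ if $L=1$. The choices of $S$ and $\beta$ now give
admissibility.
\end{proof}

\begin{lemma}\label{sep}
Let two switches of type $1$ satisfy \eqref{loop} with the same admissible $g$. Suppose their
values of $\theta'$ differ by at least $\theta/n$, and their values of $\mu$ by at most
$\lambda/n$. Suppose also that, until one of them has $|V|=\kappa^{-2}$, their functions $P$
differ by $O(\lambda/n)$ and oscillate by $O(\lambda/n)$ on intervals of length $d/\sigma^2$.
Then their firing times differ by at least $n/\lambda$.
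\end{lemma}

\begin{proof}
Between $s_1$ and $s_*$, a parcel crosses the screen in a time at most $d/\sigma^2$ and
accumulates $\int a\,ds\ge\kappa^2$. So $e(d,s)=P(s)+O(\lambda/n)$. By \eqref{X} and
\eqref{fresh}, $x=X/\sigma$ solves
$$x_s=\big(P/\rho-\mu+O(\lambda/n)\big)x+f,\qquad c'\le f\le C,\quad c'\le x(s_1)\le C .$$
The ratio of the two functions $x$ is therefore at most $Ce^{C\lambda\kappa/n}$, whereas the
ratio of the seeds is at least $e^{\theta\kappa/(\rho n)}$. When the first switch reaches
$V=\kappa^{-2}$, the second thus has $X\le\kappa^{-2}e^{-\kappa/n}$. Its growth rate is at most
$C$, so the two times $s_*$ differ by at least $c'\kappa/n=c'n/\lambda^2$. Since
$0\le s_f-s_*\le\log\kappa$, the lemma follows.
\end{proof}

\section{The domain}\label{s-domain}

Now $\lambda$ is fixed. Four parameters remain, and they are chosen in this order: a small
viscosity $\nu$, a large radius $b$, a large length $R$, and a small spacing $h$. Constants
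$C_1$ may depend on $\lambda$ but on none of these four. Constants $C_\nu$ may depend also on
$\nu$, and constants $C_b$ also on $\nu$ and $b$.

\paragraph{The tree.}
The root $o$ has type $1$. A vertex of type $1$ has $n_v=1$ child, of type $2$. A vertex of type
$2$ has $n_v=n$ children, of type $1$, with $\theta'=\theta(1+k/n)$, $0\le k<n$. All other
vertices have $\theta'=\theta$. The child of the root is called $p_0$. Put $\ell_o=1$, and
$\ell_{v'}=\kappa_v^{-1/2}\ell_v$ for each child $v'$ of $v$. By \emph{$v$-units} we mean
$x/\ell_v$, $t/\ell_v^2$ and $\ell_vu$; the equations \eqref{NS} are the same in these units.
The time variable of the switch at $v$ is $s=\kappa_vt/\ell_v^2$, which is time in the units of
its children.

\paragraph{The pipes.}
Let $R'=R+C_1b$. To $v$ we attach a rectangle with consecutive corners $A^+,C^+,A^-,C^-$ and
sides $|A^+C^+|=R'$, $|C^+A^-|=LR'$ in $v$-units. Its oriented \emph{switch edges} are
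$A^+\to C^+$ and $C^-\to A^-$. Its \emph{plain edges} are $C^+\to A^-$ and $A^+\to C^-$. Each
child $v'$ is joined to $v$ by two straight \emph{links}, $C^-_v\to A^+_{v'}$ and
$A^-_{v'}\to C^+_v$.

The rectangle of $v'$ is parallel to that of $v$, and its diagonal $A^+A^-$ has the direction
of $C_v^-C_v^+$. A single child is concentric with $v$. If there are $n$ children, their
centres lie on the normal through the centre of $v$, on one side, at distances $(1+k/n)R'$. The
rectangles of the descendants of such a child lie within $C\lambda^2R'/n$ of its centre. Hence
no two edges cross. The graph accumulates at a Cantor set $\mathcal C$, with $n$ pieces and
ratio $\lambda^2/n$ in each generation, so that
\begin{equation}\label{dimC}
\dim_{\mathcal H}\mathcal C=\frac m{m+2}.
\end{equation}

Thicken the edges of $v$, and the links to its children, into circular pipes. The radius in
$v$-units is $b_v=b$ for type $1$ and $b_v=b\sqrt n$ for type $2$. The central fraction $R/R'$
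of each pipe is called an \emph{arm}. Switch arms have length $R$ and plain arms length $LR$.
The two link arms leading to $v'$ have total length $l_{v'}R$, with $l_{v'}\le C$. At each
corner we join the remaining pieces into a smooth connected \emph{junction}, obtained by
dilating one of finitely many fixed shapes by $b\ell_v$.

The four junctions and four arms of $v$ form its \emph{bridge}. Let $\Omega_v^\circ$ be the
bridge together with the link arms to the children of $v$, and let $\Omega^\circ$ be the domain
formed by all these sets. Let $\vol_v=\pi b_v^2R$. In an arm we use coordinates $(x,y,z)$ with
$e_z$ along its orientation. In each link arm we mark cross-sectional \emph{slabs} of thickness
$\sqrt\nu$, at spacing $b$.

\paragraph{The friction.}
Let $\mathcal K$ be a prolate spheroid. Its Stokes resistance matrix $\mathsf M$ has a simple
axial eigenvalue $m_\parallel$ and a double eigenvalue $m_\perp$ with
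$m_\parallel<m_\perp<2m_\parallel$ \cite{HB}. We define a matrix field $A=tO\mathsf MO^T$ on
$\Omega_v^\circ$, where $t>0$ and $O$ is a rotation.

Fix a function $\varsigma(x)$ with $|\varsigma|+|\varsigma'|\le C$ and
$|\int_0^x\varsigma|\le Cb^{1/2}$, equal to $\pm1$ outside a set of density $O(b^{-1/2})$. In a
switch arm, where $\varsigma=\pm1$, tilt the axis of $\mathcal K$ slightly in the $yz$-plane and
choose $t$ so that
\begin{equation}\label{A}
A_{zz}=\beta+\kappa a(\varsigma y),\qquad
A_{yz}=-\varsigma\big(c\kappa a(\varsigma y)+\sigma\kappa^2/W\big),\qquad A_{xy}=A_{xz}=0 .
\end{equation}
This is possible because $|A_{yz}|/A_{zz}$ is small and $m_\parallel\ne m_\perp$. Set
$\mu=(\av{A_{yy}}-c^2\kappa)/\kappa$, which lies in $[1/2,3]$. For siblings the values of $\mu$
differ by an exponentially small amount. In the rest of each arm, align the axis with $e_z$ and
take $A_{zz}=\beta$. In junctions use the same $t$ and any fixed axis.

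\paragraph{The obstacles.}
In $v$-units, consider the cubes of the lattice $h\mathbb Z^3$ that lie in $\Omega_v^\circ$ at
distance at least $\sqrt\nu$ from $\partial\Omega_v^\circ$ and from the slabs. From each such
cube $Q$, with centre $x_Q$, remove the closed set $x_Q+h^3\nu^{-1}t(x_Q)O(x_Q)\mathcal K$. What
is left of $\Omega^\circ$ and $\Omega_v^\circ$ is called $\Omega$ and $\Omega_v$. The domain
$\Omega$ is bounded, and $\partial\Omega$ is smooth outside $\mathcal C$.

\begin{lemma}\label{corr}
For $f\in H^1_0(\Omega)$ we have
\begin{equation}\label{poin}
\sum_v\ell_v^{-2}\|f\|^2_{L^2(\Omega_v)}\le C\nu\|\nabla f\|_2^2 .
\end{equation}
There is a linear map $\Pi$ on continuous solenoidal fields which changes a field only in the
perforated cubes and yields a solenoidal field vanishing on the obstacles. In $v$-units, on
$\Omega^\circ_v$,
$$\|\Pi f\|_\infty\le C_1\|f\|_\infty,\qquad\|\Pi f-f\|_3\le\e_h\|f\|_\infty,\qquad
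\nu\|\nabla(\Pi f-f)\|_2^2\le C_1\vol_v\|f\|_\infty^2+\e_h\|f\|^2_{\rm Lip},$$
where $\e_h\to0$ as $h\to0$ and the norms on the right are taken over the perforated cubes. If
$\phi\in H^1_0(\Omega)$ is solenoidal on these cubes, then
\begin{equation}\label{brink}
\Big|\nu\int\nabla(\Pi f-f):\nabla\phi-\sum_Q\int_QAf\cdot\phi\Big|
\le\e_h\|f\|_{\rm Lip}\|\phi\|_{H^1}.
\end{equation}
\end{lemma}

\begin{proof}
The obstacle in $Q$ has capacity at least $c'h^3/\nu$, so
$\|f\|^2_{L^2(Q)}\le C\nu\|\nabla f\|^2_{L^2(Q)}$. Perforated cubes fill a fixed fraction of
every ball of radius $C\sqrt\nu$ centred in $\Omega_v^\circ$. Poincar\'e's inequality on these
balls gives \eqref{poin}.

Let $r=h^3$; here constants may depend on $\nu$. Take the decaying exterior Stokes flow equal to
$f(x_Q)$ on the obstacle, and its pressure. Cut off the pressure and a vector potential of the
flow in the shell $h/8<|x-x_Q|<h/4$. This gives a solenoidal field $k_Q$. Outside the obstacle,
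its Stokes residual is supported in the shell and is $O(rh^{-3}|f(x_Q)|)$. By balance of forces,
the integral of this residual is $-\nu^{-1}h^3A(x_Q)f(x_Q)$.

Let $\Theta_Q$ be the Poincar\'e vector potential of $f-f(x_Q)$ centred at $x_Q$. Let $\chi_Q$
be a cutoff on the scale of the obstacle, equal to $1$ on it. Set
$$\Pi f=f-\sum_Q\big(k_Q+\curl(\chi_Q\Theta_Q)\big).$$
The second correction is bounded by $C_1\|f\|_\infty$, has gradient bounded by
$C_1\|f\|_{\rm Lip}$, and has support of total measure tending to $0$. The first satisfies
$|k_Q|\le C_1|f(x_Q)|\min(1,C_\nu r/|x-x_Q|)$ and
$\nu\|\nabla k_Q\|_2^2\le C_1h^3|f(x_Q)|^2$. This gives the three bounds. For \eqref{brink},
integrate by parts in each $Q$ and replace $\phi$ by its mean over $Q$ when it is paired with
the residual. The error is $O(h^{5/2}|f(x_Q)|\,\|\nabla\phi\|_{L^2(Q)})$. Sum over $Q$.
\end{proof}

By interpolation, also $\|\Pi f-f\|_{H^{2/5}}\le\e_h\|f\|_{\rm Lip}$.

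\section{The comparison field}\label{s-approx}

We work with the globally modified equations of \cite{CRK}:
\begin{equation}\label{mod}
\int\big(u_t+f_\Lambda\,u\cdot\nabla u\big)\cdot\phi+\nu\int\nabla u:\nabla\phi=0
\quad(\phi\in\V),\qquad f_\Lambda(t)=\min\Big(1,\frac{\Lambda}{\|\nabla u(t)\|_2}\Big).
\end{equation}
For $u_0\in C^\infty_{0,\sigma}(\Omega)$, Galerkin's method gives a global solution
$u\in H^1_{\rm loc}([0,\infty);\V)$ satisfying the energy identity. Indeed, when the equation is
differentiated in $t$ and tested with $u_t$, the nonlinear terms are at most
$C\Lambda\|u_t\|_2^{1/2}\|\nabla u_t\|_2^{3/2}$. The set $\{f_\Lambda<1\}$ has measure
$O(\Lambda^{-2})$.

\paragraph{Currents.}
For $0<\delta\le1$, let $\psi_\delta$ be a radial profile on the cross-section of an arm. We
require that it vanish at the wall, equal $1$ at distance $\ge\delta$ from the wall, have mean
$1$, and satisfy $|\psi_\delta|+\delta|\nabla\psi_\delta|\le C$.

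For a vertex $v$ with parent $p$, let $\varphi_v$ be a solenoidal field vanishing on
$\partial\Omega^\circ$ and supported in the two bridges and the links between them. In each arm
it has the form $\gamma\psi_1e_z$, with the following values of $\gamma$:
\begin{itemize}
\item $1/2$ in the four arms of $v$, in $v$-units;
\item $\lambda/n_p$ in the two links, in $p$-units;
\item $-\lambda/(2n_p)$ in the switch arms and $\lambda/(2n_p)$ in the plain arms of $p$, in
$p$-units.
\end{itemize}
These fluxes balance at every junction. To define $\varphi_v$ in a junction, first change
$\psi_1$, over a length comparable to $b$, into a dilated bump profile. This is done by adding
the curl of a cutoff azimuthal potential. Then use a dilate of a fixed smooth field. In this way
$\|\varphi_v\|_{\rm Lip}\le C_1$.

A field in $\V$ has equal fluxes through the two oriented links leading to $v$. Define the
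\emph{current} $I_v(t)$ by requiring $u-WI_v\varphi_v$ to have zero flux through them. Put
$I_o=0$, and
$$J_v=\frac\lambda{n_v}\sum_{v'\text{ child of }v}I_{v'},\qquad i_v=\frac{I_v-J_v}2 .$$
Let $e_v,V_v,D_v,\D_v,P_v$ be given by \eqref{sw} with $i=i_v$. The data are zero, except that
$V_{p_0}(0)=\sigma$. Define
$$\Phi_v=\tfrac12\big((L+1)I_v+(L-1)J_v\big)+\D_v,\qquad
\Psi_v=\D_v-\tfrac12\big((L-1)I_v+(L+1)J_v\big).$$
These will be the time integrals, with damping, of the pressure differences at the input and
the output of the bridge. Note that
\begin{equation}\label{alg}
i_v=\frac{\Phi_v-\D_v-LJ_v}{1+L},\qquad
\Psi_v=\frac{2L\D_v-(L-1)\Phi_v}{1+L}+O(|J_v|).
\end{equation}
Type $2$ amplifies a pulse by $4/3$. Type $1$ has no gain, but its $\Phi$ does not contain $J$
and its $\Psi$ does not contain $I$. This will decouple the generations.

\paragraph{The field.}
In a switch arm of $v$, let $\chi$ be a cutoff that vanishes within distance $1$ of the boundary
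of the arm and equals $1$ beyond distance $b^{1/2}$, with first and second derivatives
$O(b^{-1/2})$. With $\zeta(y)=\int_0^y(e_v-D_v)$ and $\varsigma_\pm=\max(\pm\varsigma,0)$, set
$$U^s=\curl\Big(\chi W\big[\varsigma_+\zeta(y)-\varsigma_-\zeta(-y)\big]e_x
-\chi\kappa V_v\Big(\int_0^x\varsigma\Big)e_z\Big),$$
and $U^s=0$ outside the switch arms. Let
$$U^\circ=W\sum_{v\ne o}I_v\varphi_v+U^s,\qquad U=\Pi U^\circ,\qquad w=u-U .$$
Then $w$ has zero flux in every link. In a bridge, its fluxes through the two switch arms are
opposite, and so are its fluxes through the two plain arms.

The reference datum $\bar u_0$ is the value of $U$ at $t=0$ when $I_{p_0}=4/3$ and all other
currents vanish. The set $\mathcal U$ will be a small ball in $\V$ about $\bar u_0$.

From now on $|f|$ and $(f,g)$ denote the $L^2$ norm and inner product in $v$-units, with the
measure divided by $\vol_v$. Let $Z_v\ge1$ be a bound for $\sup_t|u|$ on $\Omega_v$ and for
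$(\nu\int|\nabla u|^2dt)^{1/2}$ on $\Omega_v$ over time intervals of length at most $1$. We say
that $v$ is \emph{controlled up to time $T$} if, on $[0,T]$,
\begin{itemize}
\item[(a)] $Z_x\le\Gamma^{1+\operatorname{dist}(x,v)}$ for every vertex $x$;
\item[(b)] $|I_v|+\sum_{v'}|I_{v'}|\le\e_0$ for $t\le T-T_2$, in $v$-units, the sum being over
the children of $v$.
\end{itemize}
The constants $\e_0,\Gamma,T_2$ depend only on $\lambda$. We fix $\e_0$ in Lemma \ref{rel},
independently of the other two, which are fixed in Section \ref{s-proof}. For $v=o,p_0$ we will
have $T<T_2$, so that (b) is empty.

We write $o(1)$ for a quantity that can be made as small as we wish by choosing $\nu,b,R,h$ and
the radius of $\mathcal U$ in this order. The choice is the same for all vertices, by
self-similarity and \eqref{poin}. The parameter $\Lambda$ is then taken large, depending on the
number of generations under consideration.

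Let $\vt_v$ equal $1$ on the bridge of $v$ and decrease to $0$ along each adjacent link arm. We
take it equal to $1$ on the nearer two thirds of the arm and to $0$ on the last sixth. It is a
function of $z$ that varies only inside the slabs, with $|\vt_v'|+|\vt_v''|\le C_b/R$. If
$f\in H^1_0$ is solenoidal with zero flux in these links, then $(\vt_v^2)'f_z$ has mean zero on
each slab. Applying $B$ slab by slab, we obtain the solenoidal field
$$\mathsf Tf=\vt_v^2f-\mathsf Bf,\qquad\mathsf Bf=B\big((\vt_v^2)'f_z\big).$$
It lies in $\V$, since it is supported in a smooth part of $\Omega$. The slabs contain no
obstacles. Hence $\mathsf B$ has norm at most $C_b/R$ from $L^2$ to $H^1$ and from $H^{-2/5}$ to
$H^{2/5}$. We use here, and below, that multiplication by the indicator of a uniformly Lipschitz
set is bounded on $H^{\pm2/5}(\R^3)$.

In an arm, let $Wi_e\psi_1e_z$ be the value of $W\sum I_v\varphi_v$. Put $f_e=W\beta i_e$ in
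plain and link arms, and $f_e=W(\beta i_v+(\partial_t+\beta)\D_v)$ in switch arms, in the units
of the arm.

\begin{lemma}\label{res}
Let $v$ be controlled. On $\operatorname{supp}\vt_v$ we have
$\|U^\circ\|_{\rm Lip}+\|\partial_tU^s\|_\infty\le C_1$. For $t\le T-T_2$ we have
$\|\nabla U^\circ\|_\infty\le C_1\e_0$, with a constant independent of $\Gamma$ and $T_2$. Let
$\phi\in H^1_0(\Omega)$ be solenoidal outside the slabs, and supported in
$\operatorname{supp}\vt_v$ or in the union of two such sets for adjacent controlled vertices.
Then
\begin{equation}\label{res1}
(\Pi\partial_tU^s+U\cdot\nabla U,\phi)+\nu(\nabla U,\nabla\phi)
=\vol_v^{-1}\sum_ef_e\int_e\phi_z+o(1)\sqrt\nu\,|\nabla\phi| .
\end{equation}
\end{lemma}

\begin{proof}
The currents are bounded by (a). The bounds on $U^\circ$ follow from \eqref{b1}, from Lemma
\ref{sleep} before $T-T_2$, and from the growth bound for \eqref{sw} afterwards. No derivative
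of $i_v$ enters $\partial_tU^s$.

Call \emph{bad} the junctions, the unperforated parts, the wall layers of width $1$, and the
parts of the switch arms where $\chi\ne1$ or $|\varsigma|\ne1$. For large $R$ the bad set has
relative volume at most $C_1b^{-1/2}$. In the rest of a switch arm,
$$U^\circ=\big(0,\ \varsigma\kappa V,\ W(i+D-e(\varsigma y))\big).$$
By \eqref{A} and \eqref{sw}, the field $\partial_tU^s+U^\circ\cdot\nabla U^\circ+AU^\circ$ has
$x$-component $0$ and $z$-component $f_e$. Its $y$-component is a periodic function of $y$,
whose mean vanishes by the equation for $V$. So it is the derivative of a bounded periodic
pressure, which we cut off with $\chi$ and $\varsigma_\pm$. In the other arms the same field
equals $f_ee_z$ off the bad set. Thus it is $f_ee_z$, plus a gradient, plus a term bounded by
$C_1$ and supported in the bad set.

The viscous term $\nu(\nabla U^\circ,\nabla\phi)$ is at most $C_1\nu|\nabla\phi|$. Lemma
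\ref{corr} allows us to replace $U^\circ$ by $U$ and supplies the term $AU^\circ$; the nonlinear
term is written in divergence form for this purpose. Finally $|\phi|\le C_1\sqrt\nu|\nabla\phi|$
by \eqref{poin}.
\end{proof}

\section{Regularity in time}\label{s-time}

For a function on $[0,T]$ with values in a Hilbert space, put
$$[f]=\sup\ \tau^{-0.52}\|f(\cdot+\tau)-f\|_{L^2(\mathcal I)},\qquad\|f\|_*=[f]+\sup\|f\| .$$
The supremum is over $\tau>0$ and intervals $\mathcal I$ of length at most $1$ such that
$\mathcal I$ and $\mathcal I+\tau$ lie in $[0,T]$. Passing to the units of a neighbouring vertex
changes $\|f\|_*$ by at most a factor $C_1$. If $\mathfrak b$ is a bounded bilinear form and $f$
is absolutely continuous, then on any such interval
\begin{equation}\label{young}
\Big|\int_{\mathcal I}\mathfrak b(f',g)\,dt\Big|
\le C\|\mathfrak b\|\,\|f\|_*\|g\|_*^{51/52}(\sup\|g\|)^{1/52}.
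\end{equation}
Indeed, rescale $\mathcal I$ to unit length. By interpolation, the factors on the right control
$f$ and $g$ in $B^{0.51}_{2,\infty}\subset H^{0.505}$. Then $f'\in H^{-0.495}$ and
$1_{\mathcal I}g\in H^{0.495}$.

Let $\omega$ be $1$, or $\vt_x^2$, or $1-\vt_x^2$ for a vertex $x$. For an arm $e$, and for the
field $\varphi_v$ with coefficients $\gamma_e$, define
$$b_e=\vol^{-1}\int_e\omega(\psi_1-1)u_z,\qquad
\mathsf r=(u,\omega\Pi\varphi_v)-\vol_v^{-1}\sum_e\gamma_e\int_e\omega u_z .$$
Then
\begin{equation}\label{r}
\mathsf r=\sum_e\gamma_eb_e+\vol^{-1}\int u\cdot f,\qquad\|f\|_{H^{2/5}}\le C_b,
\end{equation}
where $f$ consists of the junction parts of $\omega\varphi_v$ and of
$\omega(\Pi\varphi_v-\varphi_v)$.

\begin{lemma}\label{time}
Suppose (a) holds for $v$. For all vertices $x$ within distance $2$ of $v$, and the
corresponding remainders $\mathsf r$,
$$\|I_x\|_*+\|\mathsf r\|_*\le C_\nu,\qquad\sup|\mathsf r|\le C_1b^{-1/2},\qquad
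\|1_{\Omega_x}u\|_*\le C_bR^{0.85},$$
where the last norm refers to values in $H^{-2/5}(\R^3)$.
\end{lemma}

\begin{proof}
The supremum bounds follow from the Cauchy--Schwarz inequality, because $\psi_1-1$ is supported
in a fraction $O(1/b)$ of the arm. Fix any vertex $x$. Let $Z$, $\mathcal J$ and $\mathcal N$ be
the maxima of $Z_y$, $[I_y]$ and $[1_{\Omega_y}u]$ over the vertices $y$ within distance $4$ of
$x$. Write $\Delta_\tau$ for a time difference. It suffices to consider $\tau\le1$.

\emph{Step 1.} Let $g=\Delta_\tau(u-W\sum I_y\Pi\varphi_y)$, where $y$ runs over $x$ and its
children. This field has zero flux in the links adjacent to $x$. Let $\|f\|_{H^{2/5}}=1$, and let
$f^\delta$ be given by Lemma \ref{app}. Then
$$\int\vt_x^2g\cdot f=\int g\cdot\mathsf Tf^\delta+\int\mathsf Tg\cdot(f-f^\delta)
+O\big(C_bR^{-1}\|g\|_{H^{-2/5}}\big),$$
where the norm is taken on $\operatorname{supp}\vt_x$. The second term is at most
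$C_b\delta^{7/5}\|g\|_{H^1}$. By \eqref{mod}, the first is at most
$$C_b\delta^{-3/5}\int_t^{t+\tau}\big(\|\nabla u\|_2+\|u\|_4^2\big)
+C_bR^{1/2}\sum|\Delta_\tau I_y| .$$
Since $\|u\|_4^2\le C\|u\|_2^{1/2}\|u\|_{H^1}^{3/2}$, the integrand has $L^{4/3}_t$ norm at most
$C_bZ^2R$. So the time integral has $L^2_t$ norm at most $C_bZ^2R\tau^{3/4}$. Choose
$\delta^2=\tau^{3/4}R^{1/2}$; if this exceeds $1$, use $\|g\|_2\le C_bZR^{1/2}$ instead. The
terms containing $\delta$ then contribute $C_bZ^2R^{0.85}\tau^{0.525}$. At each point of
$\Omega_x$, either $\vt_x$ or the weight of a child equals $1$. Hence
\begin{equation}\label{t1}
[1_{\Omega_x}u]\le C_b\big(Z^2R^{0.85}+R^{1/2}\mathcal J+R^{-1}\mathcal N\big).
\end{equation}

\emph{Step 2.} Let $\delta=\sqrt{\nu\tau}$. Let $\mathcal A$ be the azimuthal field with
$\curl\mathcal A=(\psi_1-\psi_\delta)e_z$. It vanishes at the wall and outside the unit wall
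layer. Let $\tilde\omega$ be $\omega$, cut off within distance $1$ of the ends of the arm, and
put $k=\curl(\tilde\omega\mathcal A)$. Then
$$\omega(\psi_1-1)e_z=\Pi k+\tilde\omega(\psi_\delta-1)e_z+f,\qquad\|f\|_{H^{2/5}}\le C_b .$$
Here $f$ collects the end terms, the term $\tilde\omega'e_z\times\mathcal A$, and $k-\Pi k$. Note
that $k$ does not depend on $\delta$ on the perforated cubes.

We have $\Pi k\in\V$, $\|\Pi k\|_\infty\le C_1$ and $|\nabla\Pi k|\le C_\nu\delta^{-1/2}$. By
\eqref{mod},
$$|\partial_t(u,\Pi k)|\le\nu|\nabla u||\nabla\Pi k|+C_1|u||\nabla u| ,$$
which has $L^2_t$ norm at most $C_\nu Z^2\delta^{-1/2}$. By Hardy's inequality at the wall, the
second term of the decomposition contributes at most $C\delta^{3/2}|\nabla\Delta_\tau u|$. Since
$\tau\delta^{-1/2}+\delta^{3/2}\le C_\nu\tau^{3/4}$, we obtain from \eqref{r}
\begin{equation}\label{t2}
[b_e]+[\mathsf r]\le C_\nu Z^2+C_bR^{-1}\mathcal N .
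\end{equation}

\emph{Step 3.} As in Step 2, $\partial_t(u,\Pi\varphi_x)$ has $L^2_t$ norm at most $C_\nu Z^2$.
Let $p$ be the parent of $x$. The fluxes of $w$ through the bridge arms cancel in pairs, so
\begin{equation}\label{mass}
(u,\Pi\varphi_x)=W\big[(\Phi_x-\D_x)-(\Psi_p-\D_p)+l_x\lambda I_x/n_p\big]+\mathsf r .
\end{equation}
Take for $x$ a vertex $p$ of type $2$, and each of its $n$ children $q$. The brackets are
\begin{equation}\label{block}
\tfrac32I_p+O(\lambda),\qquad I_q+\tfrac12I_p+O(\lambda),
\end{equation}
where the terms $O(\lambda)$ are linear in these same $n+1$ currents. No other current appears,
because $L=1$ for the parent of $p$ and for each $q$. This block is invertible. So $[I_x]$ also
satisfies the bound \eqref{t2}.

\emph{Step 4.} Multiply the inequalities for $x$ by $\Gamma^{-2\operatorname{dist}(x,v)}$ and take
suprema over $x$. These suprema are finite, since $u\in H^1(0,T;\V)$. With $\mathcal J$ and
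$\mathcal N$ now denoting them,
$$\mathcal N\le C_b(R^{0.85}+R^{1/2}\mathcal J+R^{-1}\mathcal N),\qquad
\mathcal J\le C_\nu+C_bR^{-1}\mathcal N .$$
The lemma follows for large $R$.
\end{proof}

\section{Energy estimates}\label{s-energy}

\begin{lemma}\label{rel}
If $v$ is controlled up to $T$, then $|\vt_vw|=o(1)$ on $[0,T]$, and
$\nu\int_{\mathcal I}|\nabla(\vt_vw)|^2=o(1)$ for intervals $\mathcal I\subset[0,T]$ of length at
most $1$.
\end{lemma}

\begin{proof}
Write $\vt=\vt_v$. Test \eqref{mod} with $\mathsf Tw$, substitute $u=U+w$, and integrate over
$\mathcal I=[t_1,t_2]$. By (a) and Lemmas \ref{corr} and \ref{res}, the normalized energy norms
of $w$ near $v$ are at most $C_1$. We consider the terms in turn.

The sum in \eqref{res1} vanishes for $\phi=\mathsf Tw$. Indeed, the fluxes of $\mathsf Tw$ are
zero in the links and cancel in pairs in the bridge. The additional term
$(1-f_\Lambda)U\cdot\nabla U$ contributes $o(1)$ when $\Lambda$ is large.

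The terms containing $\nabla\vt$ or $\mathsf B$, but no time derivative, carry a factor $C_b/R$.
The largest of them is bounded by $C_bR^{-1}\int(\|u\|_4^2+\|w\|_4^2)(\|u\|_2+\|w\|_2)\,dt$, which
is at most $C_bR^{1/2}$. After division by $\vol_v$ they are all $o(1)$. Moreover,
$$|(w\cdot\nabla(U-U^\circ),\mathsf Tw)|
\le\vol_v^{-1}\|w\|_6\|\nabla\mathsf Tw\|_2\|U-U^\circ\|_3 ,$$
and the time integral of this tends to $0$ with $h$.

Two kinds of terms with time derivatives remain. Since $U$ is built from the currents and from
$U^s$, the bounds of Lemma \ref{time} hold also with $w$ in place of $u$. By \eqref{young},
\begin{equation}\label{skew}
\Big|\int_{\mathcal I}(w_t,\mathsf Bw)\,dt\Big|\le C_bR^{-2}R^{1.7}=o(1).
\end{equation}
The other terms are $W\int_{\mathcal I}I_x'\,(\Pi\varphi_x,\mathsf Tw)\,dt$, where $x$ is $v$ or
a child of $v$. The flux terms in $(w,\vt^2\Pi\varphi_x)$ cancel, so it is a remainder of the
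form \eqref{r}. The term $(\Pi\varphi_x,\mathsf Bw)$ has $*$-norm at most
$C_bR^{-2}R^{1/2}R^{0.85}$. By \eqref{young}, these integrals are therefore at most
$C_\nu b^{-1/104}=o(1)$.

Altogether, with $y(t)=|\vt w(t)|^2$,
$$y(t_2)+\nu\int_{\mathcal I}|\nabla(\vt w)|^2
\le y(t_1)+2\int_{\mathcal I}\|\nabla U^\circ\|_{L^\infty(\operatorname{supp}\vt)}\,y\,dt+o(1).$$
By \eqref{poin}, $\nu|\nabla(\vt w)|^2\ge c_1y$, where $c_1>0$ depends only on $\lambda$. Fix
$\e_0\le\rho/16$ so small that $\|\nabla U^\circ\|_\infty\le c_1/8$ for $t\le T-T_2$. On that
range the inequality is dissipative. Since $y(0)=o(1)$, iteration over unit intervals gives
$y=o(1)$, however long the range is. On the last interval, of length at most $T_2$, apply
Gronwall's inequality. Its constant is of the type $C_1$.
\end{proof}

Let $\beta_v=\beta\ell_v^{-2}$. For a vertex $v$ with parent $p$, define, in the original time,
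$$H_vf(t)=\int_0^te^{-\beta_v(t-t')}\big(df+\beta_pf\,dt'\big).$$
Integration by parts gives $|H_vf|\le2\sup_{[0,t]}|f|$. Also $\frac{2L}{1+L}H_vD_p$ is the
output $g^+$ of the switch at $p$.

\begin{lemma}\label{law}
If $v$ and its parent $p$ are controlled up to $T$, then on $[0,T]$
\begin{equation}\label{KVL}
\Phi_v=\Phi_v(0)e^{-\beta_vt}+H_v\big(\Psi_p-l_v\lambda I_v/n_p\big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=\omega\Pi\varphi_v$, with $\omega=1$ or $\omega=1-\vt_v^2$. By Lemma \ref{rel}, $w$ is
$o(1)$ in the energy norm on the support of $\phi$. We have $\sqrt\nu|\nabla\phi|\le C_1$, the
field $\omega\varphi_v$ has Lipschitz norm at most $C_1$, and $\Pi\varphi_v-\varphi_v$ is small
in $L^3$. So replacing $u$ by $U$ in the viscous and nonlinear terms costs $o(1)$ in $L^1_t$ on
unit intervals. The field $U^s$ has zero flux and is supported where $\psi_1=1$, so it is
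orthogonal to $\omega\varphi_v$. Lemma \ref{res} now gives
\begin{equation}\label{force}
(u_t+f_\Lambda u\cdot\nabla u,\phi)+\nu(\nabla u,\nabla\phi)
=\vol_v^{-1}\sum_e\gamma_e\Big(\int_e\omega\Big)(W\partial_ti_e+f_e)+\mathsf r'+\mathsf r_1,
\end{equation}
where $\mathsf r$ is as in Lemma \ref{time} and $\mathsf r_1$ is $o(1)$ in $L^1_t$ on unit
intervals. For $\omega=1$ the left side vanishes. As in \eqref{mass}, the sum on the right is
$W$ times
$$(\partial_t+\beta_v)\Phi_v-(\partial_t+\beta_p)\big(\Psi_p-l_v\lambda I_v/n_p\big),$$
written in $v$-units. Multiply by $e^{\beta_vt}$ and integrate.
\end{proof}

A branch that has already fired cannot be followed in detail. The next lemma shows that it acts
only as a passive load. For a vertex $p$ of type $2$, let $\Omega_{\ge p}$ be the union of the
sets $\Omega_x$ over $p$ and all its descendants. In $p$-units, put
$$\E_p(t)=W^{-2}\Big(\sup_{[0,t]}|1_{\Omega_{\ge p}}u|^2
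+\sup_{\mathcal I\subset[0,t],\ |\mathcal I|\le1}\nu\int_{\mathcal I}|1_{\Omega_{\ge p}}\nabla u|^2\Big).$$
The normalized energy of a child $q$ enters with weight $\lambda/n$. The Cauchy--Schwarz
inequality therefore gives
\begin{equation}\label{CS}
|I_p|\le C\E_p^{1/2},\qquad|J_p|+\lambda|I_q|/n\le C(\lambda\E_p)^{1/2}.
\end{equation}

\begin{lemma}\label{pass}
Let $p\ne p_0$ have type $2$, and let $p$ and its parent $q$ be controlled up to $T$. Then
$\E_p(t)\le C\sup_{[0,t]}|P_q|^2+o(1)$ for $t\le T$.
\end{lemma}

\begin{proof}
Let $\vt$ equal $\vt_p$ outside $\Omega_{\ge p}$ and $1$ on $\Omega_{\ge p}$. Define $\mathsf B$
using only the two links leading to $p$. Test \eqref{mod} with
$$\vt^2u+WI_p(1-\vt^2)\Pi\varphi_p-\mathsf Bw .$$
This field is solenoidal. It lies in $\V$, as one sees by approximating $u$ with fields in
$C^\infty_{0,\sigma}$. The terms containing $\nabla\vt$ or $\mathsf B$ have time integral $o(1)$,
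exactly as in Lemma \ref{rel} and \eqref{skew}.

For the middle term use \eqref{force} with $\omega=1-\vt_p^2$. Since $q$ has type $1$, the sum
there equals $W(\partial_s+\tb)(kJ_q-\D_q)$. Here $s$ is time in $p$-units, $1\le k\le C$, and
$J_q=\lambda I_p$. By \eqref{young} and Lemma \ref{time}, $\int I_p\mathsf r'=o(1)$ after an
integration by parts. Let $Y=W^{-2}|\vt u|^2+k\lambda I_p^2$. On intervals of length at most $1$
we obtain
$$Y(s_2)+2\nu W^{-2}\int|\nabla(\vt u)|^2\le Y(s_1)+2\int I_p\,(\partial_s+\tb)\D_q\,ds+o(1).$$
By \eqref{b1}, $|(\partial_s+\tb)\D_q|\le CP_q^*$. By Lemma \ref{rel}, the links contribute at
most $C\lambda I_p^2+o(1)$ to $Y$. So \eqref{poin} and \eqref{CS} give
$$I_p^2+Y\le C\nu W^{-2}|\nabla(\vt u)|^2+o(1),$$
with $C$ independent of $\lambda$. Absorb $I_p$ by Young's inequality and iterate over unit
intervals, starting from $Y(0)=o(1)$.
\end{proof}

\section{Proofs of Theorems \ref{main-1} and \ref{main-2}}\label{s-proof}

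Let $u_0\in\mathcal U\cap C^\infty_{0,\sigma}(\Omega)$. Fix a number of generations, and let $u$
solve \eqref{mod} with $\Lambda$ large. Define
$$g_{p_0}=2e^{-\beta_{p_0}t},\qquad g_{v'}=\tfrac{2L}{1+L}H_{v'}D_v
\quad\text{for the children $v'$ of }v\ne o .$$
When Lemma \ref{fire} applies at $v$, let $t_v$ and $\tau_v$ be its waking and firing times in
the original time variable. If $v'$ is a child of $v$, put
$$T_v=\tau_v+S\ell_{v'}^2,\qquad\mathcal I_v=[\tau_v-\ell_{v'}^2,\,T_v].$$
Lemma \ref{fire} gives $T_v\le t_v+T_*\ell_v^2$ and $t_v\le t_{v'}\in\mathcal I_v$. If it applies
at $v'$ too, then $\mathcal I_{v'}\subset\mathcal I_v$. Put $T_o=T_*\ell_{p_0}^2$.

\medskip
\emph{Step 1. The induction.} We show that for each vertex $p$ of type $2$, with parent $q$, the
following hold on $[0,T_q]$:
\begin{equation}\label{ind}
\begin{gathered}
p\text{ and }q\text{ are controlled},\qquad g_p\text{ is admissible},\qquad
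\Phi_p=g_p+O(\lambda),\\
\mathcal A_p(t):=\E_p(t)^{1/2}+\sup_{[0,t]}|P_q|\le C_* ,
\end{gathered}
\end{equation}
where $C_*$ is independent of $p$ and $\lambda$. We show at the same time that each type $2$
grandchild $p'$ of $p$ satisfies
\begin{equation}\label{decay}
\mathcal A_{p'}(t)\le C\lambda^{1/2}\mathcal A_p(t)+o(1)\qquad\text{for }t<t_p .
\end{equation}

For $p=p_0$, the energy identity gives (a) and $\E_{p_0}\le C$, while (b) is empty. Since
$i_o=O(\lambda)$, Lemma \ref{sleep} gives $P_o=O(\lambda)$ and $\Psi_o=O(\lambda)$. As
$\Phi_{p_0}(0)=2+o(1)$, \eqref{ind} follows from \eqref{KVL}.

Suppose \eqref{ind} holds for $p$ and its type $2$ ancestors, and \eqref{decay} holds along the
path to $p$. By \eqref{alg} and \eqref{CS}, condition \eqref{loop} holds at $p$ with
$\xi=O(\lambda^{1/2})$. So Lemma \ref{fire} applies at $p$. Let $q'$ be a child of $p$, and $p'$
the child of $q'$. We claim that both are controlled up to $T_p$.

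Every vertex $x$ lies below the root or below a type $2$ vertex on the path to $p$, at a
distance at most $\operatorname{dist}(x,p)+2$ from it. The energy bound at that vertex yields
(a), with $\Gamma$ depending only on $\lambda$.

For (b), the currents concerned are at most $C_1\mathcal A_p$, with $C_1$ independent of $\Gamma$
and $T_2$. Choose $N_0$ with $C_1C_*\lambda^{N_0/3}\le\e_0/2$. Let $y$ be the type $2$ ancestor
$N_0$ generations above $p$, or $p_0$ if there is none. For $t<t_y$, iteration of \eqref{decay}
bounds these currents by $\e_0$. Moreover $T_p-t_y\le T_*\ell_y^2$. So (b) holds with
$T_2=2T_*(n/\lambda^2)^{2N_0+2}$, and the claim is proved.

Now Lemma \ref{law} applies to $q'$ and $p'$, and $\Phi_{q'}(0),\Phi_{p'}(0)=o(1)$. Since $g_p$
is Lipschitz on the slower time scale of $p$, we have $H_{q'}g_p=O(\lambda^2)$. By \eqref{alg}
and \eqref{CS},
$$\Phi_{q'}=g_{q'}+O(\lambda^{1/2})\qquad\text{on }[0,T_p],$$
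and $g_{q'}$ is admissible by Lemma \ref{fire}.

As long as \eqref{loop} holds at $q'$, and for $t\le T_{q'}$, Lemma \ref{fire} gives
$|P_{q'}|\le M+2$. (To apply the lemma on an initial interval, continue $\xi$ beyond it as a
constant.) Lemma \ref{pass} then gives $\E_{p'}\le C$, with a constant that does not depend on
$C_*$. Hence $J_{q'}=\lambda I_{p'}=O(\lambda)$, and by \eqref{alg} the error in \eqref{loop} is
only $O(\lambda^{1/2})$. By continuity, \eqref{loop} holds up to $T_{q'}$. Finally, \eqref{KVL}
gives $\Phi_{p'}=g_{p'}+O(\lambda)$. This proves \eqref{ind} for $p'$.

For $t<t_p$, repeat these estimates keeping the factor $\mathcal A_p(t)$. By Lemma \ref{sleep},
$|\D_p|\le\lambda\mathcal A_p$. By \eqref{b1}, $g_p$ has Lipschitz constant at most
$C\mathcal A_p$ in $p$-units. Hence $|\Phi_{q'}|\le C\lambda^{1/2}\mathcal A_p+o(1)$. Lemmas
\ref{sleep} and \ref{pass}, with \eqref{alg}, now give
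$$\mathcal A_{p'}\le C\sup|i_{q'}|+o(1)
\le C\lambda^{1/2}\mathcal A_p+C\lambda\mathcal A_{p'}+o(1).$$
This is \eqref{decay}, and the induction is complete.

\medskip
\emph{Step 2. Siblings fire at separated times.} Let $q$ be a child of a type $2$ vertex $p$,
let $p'$ be its child, and let $\kappa=\kappa_q$. We verify the hypotheses of Lemma \ref{sep}.

Until $|V_q|=\kappa^{-2}$ we have $D_q,\D_q=O(1/\kappa)$. During this time $p'$ and its children
have not woken, so their functions $\D$ are exponentially small by Lemma \ref{sleep}. The
equations \eqref{KVL} for $p'$ and for its children $q''$ give
$$\sup|I_{p'}|\le C/\kappa+C\lambda\sup|I_{q''}|,\qquad\sup|I_{q''}|\le C\sup|I_{p'}|+C/\kappa .$$
Hence $J_q=O(1/\kappa)$, and $P_q=\Phi_q/2+O(1/\kappa)$. For two siblings, the right sides of
\eqref{KVL} differ only by the link terms, which are $O(\lambda/n)$, and by $o(1)$. So their
functions $P$ differ by $O(\lambda/n)$.

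By \eqref{KVL} and \eqref{block}, the currents of $p$ and of all its children are, up to $o(1)$,
Lipschitz functions on $[0,T_p]$. Their Lipschitz constants are controlled by those of the
functions $\D$ and by powers of $1/\lambda$. The children of $p$ wake no earlier than
$\tau_p-\ell_q^2$. So \eqref{CS}, \eqref{b1} and the growth bound for \eqref{sw} bound all these
constants by $e^{C\kappa}$. Since $d=e^{-\kappa^2}$, the function $P_q=I_q/2+O(1/\kappa)$
oscillates by $O(\lambda/n)$ on intervals of length $d/\sigma^2$.

Lemma \ref{sep} shows that the firing times of siblings differ by at least
$(n/\lambda)\ell_{p'}^2$. The intervals $\mathcal I_q$ of the $n$ children of $p$ are therefore
separated by more than their common length $(S+1)\ell_{p'}^2$.

\medskip
\emph{Step 3. Passage to the limit.} Let $\Lambda\to\infty$. Since $\Omega$ is bounded and
$f_\Lambda\to1$ in measure, the usual compactness argument gives a subsequence converging to a
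Leray solution $u$ of \eqref{NS}. The convergence is strong in $L^2_{t,x}$ on bounded time
intervals, and weak in $L^2(\Omega)$ locally uniformly in $t$. Each current is a bounded linear
functional on $L^2$, so it converges locally uniformly. By a diagonal argument we may assume
that all the times $t_v,\tau_v$ converge, for the whole tree.

By the last assertion of Lemma \ref{fire}, each type $2$ vertex $p\ne p_0$ has
$I_p=2i_p+J_p\ge\rho_1/10$ on $[t_p,t_p+c'\ell_p^2]$. This passes to the limit. Let $G_p$ be one
of the link arms leading to $p$; these sets are disjoint. For almost every $t$ in that interval,
\begin{equation}\label{low}
\|u(t)\|_{L^q(G_p)}\ge c_2\ell_p^{3/q-1}\quad(1\le q\le\infty),\qquad
\|\nabla u(t)\|_{L^2(G_p)}\ge c_2\ell_p^{-1/2},
\end{equation}
where $c_2>0$ does not depend on $p$.

Along an infinite branch of the tree, the intervals $\mathcal I_v$ shrink to a time $t$, and the
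sets $G_p$ converge to a point $x\in\mathcal C$. By \eqref{low}, $t$ is a singular time and
$(x,t)$ is a singular point. Every $x\in\mathcal C$ arises in this way.

In generation $k$ there are $n^k$ intervals $\mathcal I_q$, of length $c_3(\lambda^2/n)^{2k}$.
Their gaps are at least this length, and each contains $n$ intervals of the next generation.
Give each of them mass $n^{-k}$. The resulting measure lives on singular times. It assigns to
any interval of length $\delta$ a mass at most a constant times $\delta^{m/(2m+4)}$. Hence
$$\dim_{\mathcal H}\{\text{singular times}\}\ge\frac m{2m+4}.$$
Together with \eqref{dimC}, this proves Theorem \ref{main-1} when $m$ is large.

Finally, let $\ell=\ell_p$ for the $n^k$ type $2$ vertices of generation $k$. Then $n^k$ is a
constant multiple of $\ell^{-m/(m+2)}$. Since the sets $G_p$ are disjoint, \eqref{low} bounds the
three integrals in \eqref{div}, with $T=T_o$, from below by constant multiples of
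$$n^k\ell^{2-r/2},\qquad n^k\ell^{5-q},\qquad n^k .$$
If $m$ is large, all three tend to infinity with $k$. This proves Theorem \ref{main-2}. \qed

\section{Appendix}

Fix a vertex $x$. Let $O^\circ$ be the unperforated bridge of $x$ together with its adjacent
links, closed by smooth caps beyond $\operatorname{supp}\vt_x$. Let $O$ be obtained from it by
removing those obstacles that lie at distance at least $\sqrt\nu$ from $\partial O^\circ$. Then
$O$ agrees with $\Omega$ on $\operatorname{supp}\vt_x$, and fields in $\V(O)$ have zero flux in
the links. The point of the following lemma is that its constant depends on neither $R$ nor $h$.

\begin{lemma}\label{app}
Let $\|f\|_{H^{2/5}(\R^3)}\le1$ and $0<\delta\le1$. There is $f^\delta\in\V(O)$ with
$\|f^\delta\|_2\le1$, $\|\nabla f^\delta\|_2\le C_b\delta^{-3/5}$ and
$$\Big|\int g\cdot(f-f^\delta)\Big|\le C_b\delta^{7/5}\|\nabla g\|_2\qquad\text{for all }g\in\V(O).$$
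\end{lemma}

\begin{proof}
Let $\mathbb P_G$ be the Leray projection of a domain $G$, and put
$$\mathsf K_G(\delta,f)=\inf_{\phi\in\V(G)}\big(\|\mathbb P_Gf-\phi\|_2+\delta\|\nabla\phi\|_2\big).$$
It suffices to show that $\mathsf K_O(\delta,f)\le C_b\delta^{2/5}$. We may then take for
$f^\delta$ the part of $\mathbb P_Of$ on which the Stokes operator of $O$ is at most
$\delta^{-2}$, and use the spectral theorem. Constants below are of the type $C_b$.

\emph{Step 1.} Let $G$ be uniformly smooth at a scale $\ell$. Suppose $\|f\|_2\le\ell^{2/5}$, and
suppose that for each $\delta\le\ell$ we can write $f=f_1+f_2$ with
$\|f_1\|_2+\delta\|\nabla f_2\|_2\le\delta^{2/5}$. We claim that
$\mathsf K_G(\delta,f)\le C\delta^{2/5}$ for $\delta\le\ell$.

By scaling let $\ell=1$. Write $f=\sum_{k\ge0}f^k$ with
$\|f^k\|_2+2^{-k}\|f^k\|_{H^1}\le C2^{-2k/5}$. Local $H^2$ estimates for the Neumann problem,
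summed over unit patches, show that $\mathbb P_G$ is uniformly bounded on $H^1(G)$. Let
$v=\sum_{2^k\le1/\delta}\mathbb P_Gf^k$. Then
$\|\mathbb P_Gf-v\|_2+\delta\|v\|_{H^1}\le C\delta^{2/5}$. On the boundary layer of width
$\delta$, any $g\in H^1(G)$ has squared $L^2$ norm at most $C\delta\|g\|_2\|g\|_{H^1}$. Applying
this to each term shows that $v$ has norm at most $C\delta^{2/5}$ on that layer.

Let $\chi_\delta$ be a cutoff supported in the layer and equal to $1$ on $\partial G$. Let
$\{\eta_j\}$ be a partition of unity near $\partial G$, subordinate to uniformly Lipschitz unit
patches with Bogovski\u{\i} operators $B_j$. The field $\eta_j\chi_\delta v$ has zero normal trace
on its patch. Hence
$$\phi=v-\sum_j\big(\eta_j\chi_\delta v-B_j\dv(\eta_j\chi_\delta v)\big)$$
lies in $\V(G)$ and proves the claim.

\emph{Step 2.} Apply Step 1 to $G=O^\circ$ and $\ell=1$, obtaining fields $\phi_\delta$. The
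obstacles have size comparable to $r=h^3$. On a lattice cube $Q$, the Sobolev inequality gives
$\|g\|_{L^2(B(x_Q,Cr))}\le Cr\|g\|_{H^1(Q)}$. Cut $\phi_\delta$ off near each obstacle on the
scale $r$, and restore the divergence with the Bogovski\u{\i} operator of the surrounding shell.
This gives $\tilde\phi_\delta\in\V(O)$ with
$$\|\phi_\delta-\tilde\phi_\delta\|_2+r\|\nabla\tilde\phi_\delta\|_2
\le Cr\|\phi_\delta\|_{H^1}\le Cr\delta^{-3/5}.$$
Since $\mathbb P_Of=\mathbb P_O\mathbb P_{O^\circ}f$, this proves the bound for $\delta\ge r$.

For $\delta<r$, let $g=\mathbb P_{O^\circ}f-\tilde\phi_r$. Then $\|g\|_2\le Cr^{2/5}$. The
splitting $g=(\mathbb P_{O^\circ}f-\phi_\delta)+(\phi_\delta-\tilde\phi_r)$ verifies the
hypothesis of Step 1, up to a constant. The domain $O$ is uniformly smooth at the scale $r$, so
$\mathsf K_O(\delta,g)\le C\delta^{2/5}$. Since $\mathbb P_Of=\tilde\phi_r+\mathbb P_Og$ and
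$\delta\|\nabla\tilde\phi_r\|_2\le C\delta^{2/5}$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{All} G. Allaire, \emph{Homogenization of the Navier--Stokes equations in open sets
perforated with tiny holes I}, Arch. Rational Mech. Anal. \textbf{113} (1991), 209--259.

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, \emph{Partial regularity of suitable weak
solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{35} (1982), 771--831.

\bibitem{CRK} T. Caraballo, J. Real and P. E. Kloeden, \emph{Unique strong solutions and
$V$-attractors of a three dimensional system of globally modified Navier--Stokes equations},
Adv. Nonlinear Stud. \textbf{6} (2006), 411--436.

\bibitem{FK} H. Fujita and T. Kato, \emph{On the Navier--Stokes initial value problem I}, Arch.
Rational Mech. Anal. \textbf{16} (1964), 269--315.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the
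Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{GG} G. P. Galdi and F. Gazzola, \emph{Blow-up and uniqueness of Leray--Hopf solutions to
forced Navier--Stokes equations}, arXiv:2606.15189.

\bibitem{GHH} M. Gei{\ss}ert, H. Heck and M. Hieber, \emph{On the equation $\dv u=g$ and
Bogovski\u{\i}'s operator in Sobolev spaces of negative order}, Oper. Theory Adv. Appl.
\textbf{168} (2006), 113--121.

\bibitem{GS1} J. Geng and Z. Shen, \emph{Resolvent estimates for the Stokes operator in bounded
and exterior $C^1$ domains}, arXiv:2401.03222.

\bibitem{GS2} J. Geng and Z. Shen, \emph{Resolvent estimates in $L^\infty$ for the Stokes
operator in nonsmooth domains}, arXiv:2408.03844.

\bibitem{HB} J. Happel and H. Brenner, \emph{Low Reynolds Number Hydrodynamics}, Prentice-Hall,
1965.

\bibitem{Hey} J. G. Heywood, \emph{Epochs of regularity for weak solutions of the Navier--Stokes
equations in unbounded domains}, T\^ohoku Math. J. \textbf{40} (1988), 293--313.

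\bibitem{Hof} R. M. H\"ofer, \emph{Homogenization of the Navier--Stokes equations in perforated
domains in the inviscid limit}, arXiv:2209.06075.

\bibitem{LR} Z. Lei and X. Ren, \emph{A simplified proof of finite-time blowup of Navier--Stokes
with smooth forcing}, arXiv:2611.41379.

\bibitem{Leray} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta
Math. \textbf{63} (1934), 193--248.

\bibitem{Mon} S. Monniaux, \emph{Navier--Stokes equations in arbitrary domains: the Fujita--Kato
scheme}, Math. Res. Lett. \textbf{13} (2006), 455--461.

\bibitem{OAI} OpenAI, \emph{Finite time blowup for Navier--Stokes}, preprint, 2026.

\bibitem{Sch76} V. Scheffer, \emph{Turbulence and Hausdorff dimension}, Lecture Notes in Math.
\textbf{565}, Springer, 1976, 174--183.

\bibitem{Sch87} V. Scheffer, \emph{Nearly one dimensional singularities of solutions to the
Navier--Stokes inequality}, Comm. Math. Phys. \textbf{110} (1987), 525--551.

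\bibitem{Shen12} Z. Shen, \emph{Resolvent estimates in $L^p$ for the Stokes operator in Lipschitz
domains}, Arch. Ration. Mech. Anal. \textbf{205} (2012), 395--424.

\bibitem{Shen26} Z. Shen, \emph{Resolvent estimates for the Stokes operator in a
three-dimensional Lipschitz domain}, arXiv:2609.02552.

\bibitem{Sohr} H. Sohr, \emph{The Navier--Stokes Equations: An Elementary Functional Analytic
Approach}, Birkh\"auser, 2001.

\bibitem{Tao} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes
equation}, J. Amer. Math. Soc. \textbf{29} (2016), 601--674.

\end{thebibliography}

\end{document}
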